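\documentclass[reqno,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Fc}{F^{\mathrm c}}
\newcommand{\Fr}{F^{\mathrm r}}
\newcommand{\Fe}{F^{\mathrm e}}
\newcommand{\Fs}{F^{\mathrm s}}
\newcommand{\Fh}{F^{\mathrm h}}
\newcommand{\Wf}{W^\flat}

\begin{document}
\title{Finite time blow-up of a rarefied gas under specular reflection boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Boltzmann equation for cutoff Maxwell molecules in a fixed container with specularly reflecting walls and no external field. We construct a bounded $C^\infty$ domain in $\R^3$ and a nonnegative, smooth, compactly supported initial datum for which the solution and its density become unbounded in finite time.
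\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A dilute gas in a bounded container $\Omega\subset\R^3$ is described by a distribution $F(t,x,v)\ge0$ which solves the Boltzmann equation
\begin{equation}\label{B}
\p_tF+v\cdot\nabla_xF=Q^+(F,F)-\rho_FF,\qquad \rho_F=\int_{\R^3}F\,dv .
\end{equation}
We consider Maxwell molecules with angular cutoff:
\[
Q^+(f,g)(v)=\int_{\R^3}\int_{\mathbb S^2}b\Big(\frac{v-v_*}{|v-v_*|}\cdot\sigma\Big)f(v')g(v_*')\,d\sigma\,dv_*,\qquad v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .
\]
Here $b\ge0$ is any nonzero continuous function on $[-1,1]$. Without loss of generality $b$ is even and $\int b\,d\sigma=1$, so $Q^+$ is symmetric. With $\mathbf n(x)$ the outward normal, the specular reflection boundary condition is
\begin{equation}\label{BC}
F(t,x,v)=F\big(t,x,v-2(\mathbf n(x)\cdot v)\mathbf n(x)\big),\qquad x\in\p\Omega .
\end{equation}
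The gas is isolated: its mass and energy are conserved.

In convex domains, solutions near a Maxwellian are global \cite{Guo,KL}. For large data, Guo, Kim, Tonon and Trescases \cite{GKTT} built weighted $C^1$ solutions for a short time, and Cao \cite{Cao} extended their theory to external fields. These papers treat cutoff kernels with velocity factor $|v-v_*|^\kappa$, $0\le\kappa\le1$. They leave the basic question of whether the short time restriction is necessary. The renormalized solutions of DiPerna and Lions \cite{DL} are global but come with no pointwise bound. See \cite{HJKLP} for a recent conditional theory and \cite{Zhu} for one space dimension.

Blow-up has long been known when the loss term is deleted \cite{ACI}. For the full equation, singularities were found recently for very hard potentials, which lie beyond the hard sphere value $\kappa=1$. Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY} lifted an imploding Euler flow to the Landau equation with $\kappa>\sqrt3$. Very hard potentials for the Boltzmann equation are treated in \cite{JSWZZ} with cutoff and in \cite{NC} without it. Obstructions to this route are discussed in \cite{GHS}.

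We show that blow-up occurs for the physical exponent $\kappa=0$, by a different mechanism. Let $(r,\theta,s)$, $s=x_3$, be cylindrical coordinates, and let $L^\infty_k$ have the norm $\|\la v\ra^kF\|_\infty$. Fix a bounded $C^\infty$ domain of revolution $\Omega_0$ which coincides with $\{r>1\}$ near the circle $\mathcal C=\{r=1,\ s=0\}$. A solid torus with a flattened inner wall is an example.

\begin{theorem}[Finite time blow-up]\label{main}
There are a bounded $C^\infty$ domain of revolution $\Omega$, a datum $0\le F_0\in C_c^\infty(\Omega\times\R^3)$ and a time $0<T<\infty$ with the following properties. The problem \eqref{B}, \eqref{BC}, $F(0)=F_0$ has a unique mild solution on $[0,T)$, which belongs to $C^\infty([0,T);L^\infty_k)$ for every $k$. Along a sequence $t_n\uparrow T$,
\[
\|\rho_F(t_n)\|_\infty\ge\frac c{T-t_n},\qquad (T-t_n)^k\|F(t_n)\|_\infty\to\infty\quad\text{for every }k .
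\]
One can take $\Omega$ equal to $\Omega_0$ outside any given neighborhood of $\mathcal C$ and arbitrarily close to $\Omega_0$ in the $C^\infty$ topology, with $T$ and the mass and energy of $F_0$ arbitrarily small.
\end{theorem}

To our knowledge this is the first singularity from smooth rapidly decaying data for a kernel in the range $0\le\kappa\le1$. Our domain is not convex, and the proof uses $\kappa=0$. We make no claim about hard spheres, convex domains or the torus.

The mechanism is runaway evaporative cooling, an idea from atomic physics \cite{Hess,LRW}. If the fastest particles of a trapped gas are removed and the rest is left to thermalize, the phase space density increases. We let a thin cold ring of gas fly along the wall towards $\mathcal C$. To such a gas a fixed wall looks like a moving mirror; this is Hayes' equivalence principle \cite{Hayes}. A sequence of grazing reflections can trap the gas, compress it and remove its fast particles. The $n$-th cooling stage lasts a time comparable to $\tau_n=\exp(-n^{0.9})$ and acts on velocities of size $q^n$, $q<1$. The times are summable. The wall is smooth because its amplitude is smaller than every power of its length scales. Infinitely many reflections in finite time were first arranged by Halpern \cite{Hal}.

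There are three difficulties. First, the front of the ring is too dilute to thermalize, and its evolution would be out of our control. We give the ring a small swirl which varies from front to back. The wall then measures the centrifugal force and discards the front and the back before they can do harm.

Second, all discarded gas stays in the container and keeps colliding with the cold core. Reflections do not decrease $F$, so this gas is not small pointwise. We disperse it on curved ramps and control its collision products with an anisotropic weight.

Third, any error in the mean velocity grows by a factor $q^{-1}$ per stage relative to the thermal speed. We control it with many time derivatives, which commute with the boundary condition. No derivative in $x$ or $v$ is taken along the billiard flow.

Section 2 contains the collision estimates, Section 3 the homogeneous cooling cycle, and Section 4 the wall. Sections 5 and 6 estimate the gas outside and inside the core. Section 7 proves Theorem \ref{main}. Statements about trajectories hold for almost every trajectory.

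\section{Local existence and estimates for the gain term}

Carleman's representation reads
\begin{equation}\label{Car}
Q^+(f,g)(v)=4\iint b\,\frac{f(v+x)g(v+y)}{|x-y|}\,\delta(x\cdot y)\,dx\,dy
=4\int\frac{f(v')}{|v-v'|}\int_\Pi\frac{b\,g(v_*')}{|v'-v_*'|}\,dv_*'\,dv' .
\end{equation}
Here $b$ is evaluated at $(|y|^2-|x|^2)/|x-y|^2$, and $\Pi$ is the plane through $v$ normal to $v-v'$. We call $v',v_*'$ the parents of $v$. Splitting according to whether $|y|\le|x|$ gives, for $f,g\ge0$,
\begin{equation}\label{basic}
Q^+(f,g)\lesssim\rho_f\|g\|_\infty+\rho_g\|f\|_\infty .
\end{equation}

Write $v=(w,p)\in\R^2\times\R$ and $d=|v|$. If $|v'|\le d/2$, then $\Pi$ is at distance at least $d/3$ from the origin, and $|v'-v_*'|\ge|v_*'|/2$. In $\Pi\cap B_R$ the sets $\{|w|\le l\}$ and $\{|p|\le l\}$ then have areas $O(l^2R/d)$ and $O(lR^2/d)$. This is trivial if $l\ge d/10$. Otherwise, if the set is nonempty, the complementary component of the normal to $\Pi$ is $\gtrsim d/R$. Hence, for decreasing $\phi,\gamma$, the inner integral in \eqref{Car} for $g=\phi(|w|)\gamma(|p|)$ is
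\begin{equation}\label{plane}
\lesssim\frac1d\sum_{R\ge d/3\ \mathrm{dyadic}}\Big(\gamma(R/4)\int_{|w|\le R}\phi\,dw+R\,\phi(R/4)\int_{|p|\le R}\gamma\,dp\Big).
\end{equation}

\begin{lemma}[Local existence]\label{local}
Let $\Omega$ be bounded and smooth, and $0\le F_0\in C_c^\infty(\Omega\times\R^3)$. There is a unique maximal mild solution which is locally bounded in $L^\infty_6$. It is nonnegative and $C^\infty$ in time with values in every $L^\infty_k$. It continues as long as $\rho_F$ is bounded.
\end{lemma}

\begin{proof}
The billiard flow is defined almost everywhere and preserves measure and $|v|$ \cite[Ch.~6]{CFS}. Use \eqref{Car} when a parent has size at most $|v|/2$, and \eqref{basic} otherwise. This gives $\|Q^+(f,g)\|_{L^\infty_k}\lesssim\rho_f\|g\|_{L^\infty_k}+\rho_g\|f\|_{L^\infty_k}$ for $k>3$. Contraction and Gronwall's inequality give existence, uniqueness and continuation. The exponential form of Duhamel's formula gives the sign. The values $\p_t^jF(0)$ computed from \eqref{B} lie in $C_c^\infty(\Omega\times\R^3)$, so difference quotients in time converge by the same estimate.
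\end{proof}

\begin{lemma}\label{omega}
Let $\omega_0(w,p)=\la w\ra^{-11/4}\la p\ra^{-4}+\la v\ra^{-13/4}$. Then $Q^+(\omega_0,\omega_0)\lesssim\la v\ra^{-13/4}$.
\end{lemma}

\begin{proof}
By \eqref{basic} we may assume $d\ge1$. If one parent is at most $d/2$, the first term of $\omega_0$ contributes $d^{-15/4}$ by \eqref{plane}, and the second contributes $d^{-13/4}$. Now restrict both parents to size at least $d/2$. The two terms have $\int f/|v-v'|$ bounded by $d^{-7/4}$ and $d^{-5/4}$, and plane integrals bounded by $d^{-7/4}$ and $d^{-9/4}$. Putting the first term in the first slot whenever it occurs, we get $d^{-7/2}$.
\end{proof}

For $K^2\lesssim\e\lesssim K\le1$ put $L=\log(2+1/\e)$ and
\begin{equation}\label{W}
W=\frac1{(\e+|w|+d^2)^2(K+|p|+d^2)},\qquad \Wf=\frac1{(\e+|w|+d^2)^2(K+d+d^2)}\le W .
\end{equation}

\begin{lemma}\label{gain}
Let $f,g\ge0$.
\begin{itemize}
\item[(i)] If $d\gtrsim K$ and $f$ is supported in $B_{d/2}$, then $Q^+(f,W)(v)\lesssim L\rho_f\Wf(v)$.
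\item[(ii)] Let $f\le\alpha(p)(a+|w|)^{-2}$, where $\e\lesssim a\le1$ and $\alpha$ is supported in $|p|\le K'$. Let $g\le\gamma(p)(\e+|w|)^{-2}$, where $\gamma\le S/(K+|p|)$. Then for $d^2\le\e$,
\[
Q^+(f,g)\lesssim L^C\|\alpha\|_1\Big(S+K'\min\{\|\gamma\|_1/a,\ \|\gamma\|_\infty\}\Big)\Wf .
\]
\item[(iii)] $\rho_W\lesssim L^2$ and $Q^+(W,W)\lesssim L^C\Wf$.
\item[(iv)] If $E\subset B_R$, $d\lesssim R$, $K\lesssim R$ and $R^2\le\e$, then $Q^+(\mathbf 1_E,W)\lesssim L\,(R/K)R^2|E|^{1/3}\Wf$.
\item[(v)] $Q^+(f,W)\lesssim L\e^{-2}\|f\|_\infty^{1/3}\rho_f^{2/3}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{plane}, and since $W\approx d^{-6}$ for $d\ge1$, the left side is $\lesssim L\rho_fd^{-3}(1+d)^{-3}$.

(ii) In \eqref{Car} write $x=(x',x_3)$, $y=(y',y_3)$, $h=|x_3|+|y_3|$ and $c=x_3y_3$. Integrating over the line $x'\cdot y'=-c$ gives $Q^+(f,g)\lesssim\iint\alpha(p+x_3)\gamma(p+y_3)I\,dx_3dy_3$, where
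\[
I=\int_{\R^2}\frac{dx'}{(a+|w+x'|)^2(\e|x'|+|x'\cdot w-c|)(|x'|+h)} .
\]
If $|w|\le2\e$, use polar coordinates. Otherwise split at $|x'|=|w|/2$, and integrate first along $w$ in the inner region and first across $w$ in the outer one. The result is
\[
I\lesssim\frac{(L+|\log h|)^2}{(\e+|w|)^2(\e+|w|+h)}
+\frac{L\,\mathbf 1\{|w|>2\e,\ |c+|w|^2|\le|w|^2/2\}}{h\,(a|w|+|c+|w|^2|)} .
\]
The integral of the first term against $\gamma(p+y_3)dy_3$ is $\lesssim L^CS\Wf$. The second term has $y_3$-integral $\lesssim L^2/|w|^2$, because $|x_3y_3|\approx|w|^2$. So it gives the same bound where $d\le K$ or $|p+y_3|\ge d/10$.

In the remaining case note that $p$ lies between $p+x_3$ and $p+y_3$, and $h\ge\sqrt2|w|$. Thus $|p+x_3|\ge d/2$, and so $d\lesssim\min(K',h)$. The $y_3$-integral is then bounded both by $L\|\gamma\|_1/(da|w|)$ and by $L^2\|\gamma\|_\infty/|w|^2$. This proves (ii).

(iii) The first bound is a direct integration. If $d^2\le\e$, repeat the proof of (ii) with $\alpha=\gamma=(K+|p|+p^2)^{-1}$. Its remaining case disappears when we exchange the parents. If $d^2\ge\e$, collisions with a parent in $B_{d/2}$ are covered by (i). For the others use \eqref{basic} if $d\ge1$. If $d\le1$, use the previous argument with $\e+d^2$ and $K+d^2$ in place of $\e$ and $K$.

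(iv) Integrate in $y_3$, and use $|x_3||x-y|\ge(|x'\cdot y'||x_3||x|)^{1/2}$. This gives
\[
Q^+(\mathbf 1_E,W)\lesssim\frac1K\int_{\R^2}\frac{dy'}{(\e+|w+y'|)^2}\int_{E-v}\frac{dx}{(|x'\cdot y'||x_3||x|)^{1/2}} .
\]
The last integrand has norm $O(R^{1/2}|y'|^{-1/2})$ in $L^{3/2}(B_{CR})$. By H\"older's inequality the right side is $\lesssim LK^{-1}|E|^{1/3}R^{1/2}(\e+|w|)^{-1/2}$, which implies (iv).

(v) Since $W\lesssim\e^{-2}(\e+d+d^2)^{-1}$, the plane integral in \eqref{Car} is $O(L\e^{-2})$. Also $\int f/|v-v'|\lesssim\|f\|_\infty^{1/3}\rho_f^{2/3}$.
\end{proof}

\section{A stable cooling cycle for the homogeneous equation}

In this section functions depend only on $V=(w,p)$ and are even in $p$. Let $Y=L^\infty_k$ with $k\ge20$ large, and let $X$ have the norm $\|f/\omega_0\|_\infty$. Let $\mathcal E_t$ be the homogeneous Boltzmann flow and $\mathcal M$ the standard Maxwellian.

Suppose $g,\nabla_wg\in Y$. By \eqref{Car} the operator $Q^+(g,\cdot)$ has a kernel $k_g(V,V')=O(|V-V'|^{-1})$. This kernel is continuous unless $V-V'$ is parallel to the $p$-axis, as one sees by using $p$ as a coordinate on $\Pi$. Therefore
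\begin{equation}\label{cont}
V\mapsto k_g(V,\cdot)\,\omega_0\quad\text{is continuous with values in }L^1 .
\end{equation}

\begin{lemma}\label{relax}
On a complex neighborhood of $\mathcal M$ in $Y$, the flow $\mathcal E_tf$ converges uniformly, as $t\to\infty$, to the Maxwellian with the mass, momentum and energy of $f$.
\end{lemma}

\begin{proof}
The linearization at $\mathcal M$ is $\mathcal K-1$, with $\mathcal Kh=2Q^+(\mathcal M,h)-\rho_h\mathcal M$. By \eqref{cont}, $\mathbf 1_{B_R}\mathcal K$ is compact. By \eqref{Car} the rest of $\mathcal K$ has norm at most $C/k$ for large $R$, with $C$ independent of $k$. So the essential spectral radius of $e^{\mathcal K-1}$ is less than one.

Consider an eigenfunction with zero mass, momentum and energy, and eigenvalue of modulus at least one. Traceless second moments decay exponentially, so they vanish too. Bobylev's formula \cite{Bob} is
\begin{equation}\label{Bob}
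\widehat{Q^+(f,g)}(\xi)=\int b\,\hat f(\xi_+)\hat g(\xi_-)\,d\sigma,\qquad \xi_\pm=\tfrac12(\xi\pm|\xi|\sigma).
\end{equation}
As in \cite{GTW}, it shows that $\sup|\hat h|/|\xi|^3$ decays exponentially, because $\int b\,(|\xi_+|^3+|\xi_-|^3)d\sigma<|\xi|^3$. Hence there is no such eigenfunction. The linearized flow is thus exponentially stable on functions with zero conserved moments. The same holds at nearby Maxwellians, and Duhamel's formula gives the lemma.
\end{proof}

Let $D_\kappa f(w,p)=f(w,p/\kappa)$. This is the effect of compressing a slab of gas by the factor $\kappa$. Our cycle is
\begin{equation}\label{S}
\mathcal Sf(V)=q^3\big(\mathbf 1_{|p|\le R_0}\,\mathcal E_A\,D_{\kappa_2/\kappa_1}\,\mathcal E_{t_0}\,D_{\kappa_1}f\big)(qV).
\end{equation}
The short step $\mathcal E_{t_0}$ heats a denser gas slightly more. It serves to stabilize the density.

\begin{proposition}\label{cycle}
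There are $R_0,t_0>0$, $\kappa_1,\kappa_2\in(1,2)$ and $0<q<1/\kappa_2$ such that, for all large $A$, the map $\mathcal S$ has a fixed point $f_*\ge0$ with the following properties.
\begin{itemize}
\item[(a)] If $\sup|\vartheta_n-1|$ is small, the orbit $f_{n+1}=\vartheta_n\mathcal Sf_n$ starting at $f_*$ stays within $O(\sup|\vartheta_n-1|)$ of $f_*$ in $Y$. Its intermediate states $f_n(t)$, $0\le t\le t_0+A$, are even in $w$. Their densities satisfy $\rho_n(t)\ge1/2$, and all their $w$-derivatives are bounded in $Y$.
\item[(b)] With $G_n(t)=Q^+(f_n(t),f_n(t))$, the functions $\la V\ra^{10}G_n(t)$ are bounded in $C^{1/4}$.
\item[(c)] For some $\theta<1$ and a bounded linear map $c:X\to\R^2$, the operator $\mathcal L=D\mathcal S(f_*)$ satisfies
\[
\|\mathcal L^jh-q^{-j}c(h)\cdot\nabla_wf_*\|_X\lesssim\theta^j\|h\|_X .
\]
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1. The case $A=\infty$.} The limit map $\mathcal S_\infty$ factors through Maxwellians. Consider a centered Maxwellian with density $\rho$ and temperature $T$. The cut keeps a fraction $m(T)$ of the mass and leaves the variance $T(1-\epsilon(T))$ in $p$. We have $m'<0$. As $R_0\to\infty$, we have $\epsilon(1)\sim R_0^2(1-m(1))\to0$ and $0<\epsilon'(1)\to0$.

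Take $\kappa_2=1/m(1)$ and $\kappa_1=\kappa_2/(1-\epsilon(1))$. Traceless second moments relax at a rate $c_b\rho$ with $c_b>0$. So the next Maxwellian has parameters
\begin{align*}
\tilde\rho&=\kappa_2m(T)\rho,\\
\frac{3q^2\tilde T}T&=2+\kappa_2^2(1-\epsilon)+\frac23\Big(1-\frac{\kappa_2^2}{\kappa_1^2}\Big)\big(\kappa_1^2(1-\epsilon)-1\big)\big(1-e^{-c_b\kappa_1m\rho t_0}\big).
\end{align*}
Choose $q$ so that $(1,1)$ is fixed. If $R_0$ is large and then $t_0$ is small, $q<m(1)$ because $\epsilon\gg1-m$. The Jacobian at $(1,1)$ has rows $(1,m'/m)$ and $(a_1,a_2)$. Here $a_1>0$ tends to zero with $t_0$, while $a_2$ tends to $1-\kappa_2^2\epsilon'/(3q^2)\in(0,1)$. Since $a_1m'<0$, both eigenvalues lie in $(0,1)$ for small $t_0$. All states of this cycle lie in the neighborhood of Lemma \ref{relax}. Denote the fixed point of $\mathcal S_\infty$ by $f_\infty$.

\emph{Step 2. Finite $A$.} By Lemma \ref{relax} and Cauchy's estimates, $\mathcal S\to\mathcal S_\infty$ in $C^1$ near $f_\infty$. So $\mathcal S$ has an attracting fixed point $f_*=\lim\mathcal S^jf_\infty\ge0$ among functions even in $w$, and the perturbed orbit stays close to it.

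Suppose $f$ is analytic in a small strip $|\mathrm{Im}\,w|<a_0$, with all imaginary translates in a small ball about $f_\infty$. Then
\[
(\mathcal Sf)(\cdot+ia)=\mathcal S\big(f(\cdot+iqa)\big)=(\mathcal S_\infty f)(\cdot+ia)+o(1)\qquad(A\to\infty).
\]
Since $\mathcal S_\infty f$ is a cut Maxwellian, $\mathcal Sf$ has the same property when $f$ is on the orbit. Cauchy's estimates complete the proof of (a).

By (a), $|\hat f_n(t,\xi)|\lesssim_l\la\xi_w\ra^{-l}$ for every $l$. If $|\xi_w|\le|\xi|/2$, the set of $\sigma$ for which $(\xi_+)_w$ lies in a unit disc near the origin has measure $O(|\xi|^{-2})$. Thus \eqref{Bob} gives $|\hat G_n|\lesssim\la\xi_w\ra^{-3}\la\xi\ra^{-2}$, and $G_n$ is bounded in $C^{1/2}$. Interpolation with the bound in $Y$ proves (b).

\emph{Step 3. The linearization.} On $Y$, the nonzero spectrum of $D\mathcal S_\infty(f_\infty)$ consists of the two eigenvalues above and the double eigenvalue $1/q$ of the momentum. Translation invariance gives $\mathcal L\nabla_wf_*=q^{-1}\nabla_wf_*$. By perturbation, (c) holds with $Y$ in place of $X$.

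On $X$, the part of $\mathcal L$ without collisions has norm $O(e^{-A/2})$. By Lemma \ref{omega} the other part is bounded by $C_A\la V\ra^{-13/4}\mathbf 1_{|p|\le R_0/q}$, which is $o(\omega_0)$ at infinity. Hence $\mathcal L=\mathcal R+\mathcal G$ with $\|\mathcal R\|_{X\to X}\le1/2$ and $\mathcal G:X\to Y$ bounded. The identity $\mathcal L^j=\mathcal R^j+\sum_{i<j}\mathcal L^{j-1-i}\mathcal G\mathcal R^i$ proves (c).
\end{proof}

We fix $A$ so large that the damping $e^{-A/4}$ dominates the change of our polynomial weights under the dilations in one cycle. We may assume $\theta\ge e^{-A/4}$.

\section{The wall and its specular characteristics}

Near $\mathcal C$ the domain will be $\{r>1+\psi(s)\}$. It consists of stages $s_n\le s\le s_{n+1}$, $n\ge n_0$, with $s_n\uparrow0$. Stage $n$ has the parameters
\begin{equation}\label{par}
\begin{gathered}
\delta=e^{-n^{0.04}},\quad M=e^{n^{0.05}},\quad N=e^{n^{0.1}},\quad H=e^{n^{0.15}},\quad P=e^{n^{0.2}},\\
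\Lambda=e^{n^{0.3}},\quad \Theta=e^{n^{0.42}},\quad\lambda=e^{-n^{0.5}},\quad\tau=e^{-n^{0.9}},\quad\nu=q^n,\quad K_n=n\Lambda H\nu .
\end{gathered}
\end{equation}
We omit the index $n$ when possible. In the list $n,\delta^{-1},M,N,H,P,\Lambda,\Theta,\lambda^{-1},\tau^{-1},\nu^{-1}$, each term dominates every fixed power of the preceding one. We use this constantly. The number $n_0$ is chosen last, and constants do not depend on $n$ or $n_0$.

In this section axial lengths are measured in units of $\ell=\tau/N$, slopes $dr/ds$ in units of $\nu$, and heights in units of $\nu\ell$.

The speed $|v|$ and the angular momentum $J=rv_\theta$ are conserved along trajectories. For given $|v|$ and $J$, and $v_3>0$, the motion in the plane $(r,v_r)$ is Hamiltonian with $s$ as time, and reflections preserve area. We call such trajectories rays. Near $\mathcal C$, the radius $r$ is a convex function of time along every trajectory. Indeed $\dot v_r=v_\theta^2/r$, and reflections increase $v_r$.

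\subsection*{Mirrors}
The axis of the beam is a convex polygon in the $(s,r)$ plane which ends at $(0,1)$ with slope zero. At each vertex its slope increases by $2\Lambda$. Its sides, called legs, have length $N^{-3}$, except for four legs in each gate below. On the $i$-th leg let $\zeta$ be $(-1)^i$ times the height above the line of that leg, and let $p=d\zeta/ds$. Then
\begin{equation}\label{force}
\frac{dp}{ds}=(-1)^i\beta,\qquad\beta=\frac{\ell J^2}{\nu v_3^2r^3}.
\end{equation}
The beam consists of rays with $v_3\approx1$, $\beta\lesssim M$ and $|\zeta|+|p|\le\Lambda^{0.9}$.

Near a vertex $s_*$ the wall is the line through the vertex with the mean slope of the two legs, raised by $\Lambda^{-1}\varphi(\Lambda(s-s_*))$. Here $\varphi$ is smooth, $|\varphi''|\le M^C$, and $\varphi$ is cut off at $|\zeta|\approx\Lambda^{0.91}$. The lines of consecutive vertices are continued until they meet. Every corner of the wall is smoothly rounded over a length $\lambda$.

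A ray at height $\zeta$ above the incoming leg meets the wall where $\Lambda(s-s_*)\approx\zeta$. Its slope is reflected about that of the wall. With $U=2\varphi(\pm\,\cdot)$, the mirror therefore acts as
\begin{equation}\label{kick}
(\zeta,p)\mapsto(\zeta,\ p-U'(\zeta))+O\big(\Lambda^{-0.09}\la\zeta,p\ra\big).
\end{equation}
The ray meets the wall nowhere else. On short legs the force \eqref{force} alternates in sign, and its net effect over a bounded length is $O(MN^{-3})$.

Free flights and quadratic $U$ generate $SL_2(\R)$, so any fixed matrix is realized over a bounded length. A \emph{compression} by $\kappa$ is the map $(\zeta,p)\mapsto(\zeta/\kappa,\kappa p)$.

\subsection*{Traps}
A \emph{trap} of width $h\approx1$ and duration $\hat t$ is a stretch of length $\hat tN$, rounded to an even number of legs. Each of its mirrors has the potential $N^{-3}U_h$, where $U_h$ is $\frac12M^2\,\mathrm{dist}(\zeta,[0,h])^2$ mollified at scale $\lambda$. Put
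\[
\varpi=\big(p^2+2U_h(\zeta)\big)^{1/2}.
\]
Over two legs, the terms of first order in the change of $\varpi^2$ cancel, and the remainder is $O(M^CN^{-6}\la\varpi\ra^2)$. There are $O(N^4)$ legs, so
\begin{equation}\label{energy}
\varpi\text{ changes by at most }N^{-1/2}\la\varpi\ra\text{ in a trap.}
\end{equation}
Thus a ray with $\varpi\ge M^{-1}$ runs back and forth in the box $[0,h]$ at speed close to $\varpi$. Each turn takes a length $O(1/M)$.

\subsection*{Apertures}
An \emph{aperture} at level $Z$, $|Z|\lesssim M$, is a flat mirror with a notch. The notch starts at $s_*-\Lambda^{-0.05}$, has depth $\Lambda^{0.92}$, and ends at the edge $s_*+Z/\Lambda$. It ends with a concave \emph{ramp}, whose slope relative to the mirror at depth $x$ is
\[
k(x)=\Lambda H\big(1+\log(1+x)\big).
\]
Up to the error in \eqref{kick}, rays at heights above $Z$ are reflected as usual. The others hit the ramp or its rounded edge and leave the beam.

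\begin{lemma}\label{ramp}
A ray reflected by a ramp does not meet the wall again near $\mathcal C$. Fix $|v|$, $J$ and a point at axial distance $l$ from the edge, $|l|\lesssim nN$. Parametrize the reflected rays through this point by their slope $p_{\rm out}$, and let $(\zeta,p)$ be their incoming coordinates. Then
\[
\int\la\zeta,p\ra^{-35/16}\,dp_{\rm out}\lesssim\frac{M^C}{1+\Lambda H|l|}.
\]
\end{lemma}

\begin{proof}
A ray which hits at depth $x$ has $x\approx|Z-\zeta|$. It leaves with slope $p_{\rm out}=2k(x)+\Lambda\mp p\ge\Lambda H$. All later turns of the polygon add up to at most $\Lambda N^5$, which proves the first claim.

Let $l(x)=\int_0^x1/k$. Apart from a centrifugal term common to all these rays, the height at $l$ is $-x+p_{\rm out}(l+l(x))$. Since $p_{\rm out}/k(x)=2+o(1)$, keeping the height fixed gives $dx=-(1+o(1))(l+l(x))\,dp_{\rm out}$. Hence
\[
\Big|\frac{dp}{dp_{\rm out}}\Big|\gtrsim1+\frac{\Lambda H(l+l(x))}{1+x}\gtrsim\frac{1+\Lambda H|l|}{1+x}.
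\]
For $l<0$ we used $l(x)\ge|l|$, which gives $x\ge\Lambda H|l|$. Now change variables to $p$ and use $1+x\lesssim M\la\zeta\ra$.
\end{proof}

\subsection*{Knives, gates and stages}
A \emph{knife} with parameters $(h,R)$ keeps the rays with $0\le\zeta\le h$ and $|p|\le R$, and acts as the identity on them. It consists of four apertures and linear maps, since a quarter turn exchanges $\zeta$ and $p$.

A \emph{gate} at level $\beta_0\approx M$ has four legs of length one, on which the force \eqref{force} has the signs $+,-,-,+$. After the first of them $p$ has become $p+\beta$, and we remove the rays with $p+\beta>\beta_0$. After the fourth, the effects of the force on both $\zeta$ and $p$ have cancelled. A final linear map undoes the free flight. So the gate is the identity on the rays it keeps. After a knife with $R\le M^{1/2}$, it keeps all rays with $\beta\le(1-o(1))\beta_0$ and none with $\beta\ge(1+o(1))\beta_0$. All these maps hold up to errors $O(N^{-2}\la\zeta,p\ra)$.

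Divide the two evolutions in \eqref{S} into $I$ steps in total, each of duration at most a small constant $t_1$ fixed in Section 6. Stage $n$ starts with a box of width one. Its $i$-th step, $1\le i\le I$, consists of
\begin{itemize}
\item the compression prescribed by \eqref{S}, if there is one;
\item a trap of the current width $h$ and the duration of the step;
\item a \emph{filter}: $n$ repetitions of a knife $(h,M^{1/2})$ followed by a gate at level $Mq^{i/I}$.
\end{itemize}
In the last step the knife has instead the parameters $\big(\nu_{n+1}\ell_{n+1}/(\nu_n\ell_n),R_0\big)$. This width tends to $q<1/\kappa_2$, so it fits in the current box. It equals one in the units of the next stage. Steps begin and end in the middle of a leg.

The gates of step $i$ compare $|J/v_3|$ with the threshold $J_{n,i}=(Mq^{i/I}\nu/\ell)^{1/2}$. Ratios of successive thresholds tend to a number which we write as $1-10\eta$, $\eta>0$. In physical units, $s_{n+1}-s_n\approx\tau_n$ and $|s_n|\lesssim n\tau_n$.

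On stage $n$ we have $|\psi'|\lesssim K_n$ and $|\psi^{(k)}|\le q^n\exp(C_kn^{0.9})$. Set $\psi=0$ for $s\ge0$. Upstream, complete the first leg and then join $\psi$ to zero with the same bounds. Then $\psi\in C_c^\infty$, and $\psi\to0$ in $C^\infty$ as $n_0\to\infty$. This defines $\Omega$.

\subsection*{Two averaging lemmas}
Let $\gamma$ be a ray, and let $g$ be constant along the rays of given $|v|$ and $J$. The area formula gives
\begin{equation}\label{area}
\iint k(p_\gamma,p')\,g(s,\zeta_\gamma(s),p')\,dp'\,ds=(1+o(1))\int g\sum_{\text{crossings with }\gamma}\frac{k(p_\gamma,p')}{|p_\gamma-p'|}\ d\zeta'\,dp'
\end{equation}
for $k,g\ge0$. In a trap we omit the $\Lambda^{-0.05}$-neighborhoods of the mirrors. They form a negligible fraction of the length, and the jumps in \eqref{kick} then create no extra crossings.

\begin{lemma}\label{cross}
Let $E$ be a set of rays of given $|v|$ and $J$, with area $|E|$. Suppose that on an interval of length $l$ their slopes relative to $\gamma$ have total variation at most $V_0$. Then for every $\iota>0$,
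\[
\iint\mathbf 1_E(s,\zeta_\gamma(s),p')\,dp'\,ds\lesssim\iota l+|E|\,(1+V_0/\iota)/\iota .
\]
\end{lemma}

\begin{proof}
The region $|p'-p_\gamma|\le\iota$ contributes $2\iota l$. The relative slope changes sign between two crossings. So there are at most $1+V_0/\iota$ crossings at relative slope above $\iota$. Apply \eqref{area}.
\end{proof}

\begin{lemma}\label{mix}
Let $k$ be continuous and compactly supported, with $k(-p,-p')=k(p,p')$. Consider a part of a trap of length $\hat tN$. Let $|g|\le1$ be constant along the rays of given $|v|$ and $J$. Let $\bar g(p')$ be its initial average over $\zeta\in[0,h]$ and over the sign of $p'$. Then, as $n\to\infty$,
\[
\frac1N\iint k(p_\gamma,p')\,g(s,\zeta_\gamma(s),p')\,dp'\,ds=\hat t\int k(\varpi_\gamma,p')\bar g(p')\,dp'+o(1),
\]
uniformly in $g$ and in rays $\gamma$ of the beam with bounded $\varpi_\gamma$.
\end{lemma}

\begin{proof}
Write $\varpi=\varpi_\gamma$ and fix a small $\iota$. At a cost $O(\iota^{1/2})+o(1)$, discard the rays with $\varpi'\le\iota^{1/2}$ or $|\varpi'-\varpi|\le\iota^{1/2}$.

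If $\varpi\le\iota$, a remaining ray crosses $\gamma$ once in each direction per period $2h/\varpi'+o(1)$. The relative speed is $\varpi'(1+O(\iota^{1/2}))$.

If $\varpi\ge\iota$, unfold the box to a circle of length $2h$. Per unit length there are $|\varpi-\varpi'|/2h+o(1)$ encounters in the same direction and $(\varpi+\varpi')/2h+o(1)$ in opposite directions. Encounters during a turn of $\gamma$ involve only an area $O(1/M)$ of rays per turn. The turns occupy a fraction $O(1/M)$ of the length. So turns can be ignored.

In both cases the sum in \eqref{area} is $(k(\varpi,\varpi')+k(\varpi,-\varpi'))/2h$ per unit length, up to an error which vanishes as $n\to\infty$ and then $\iota\to0$.
\end{proof}

\section{Decomposition of the solution and estimate outside the core}

We return to physical units, except for $\zeta$, $p$ and $\varpi$. All functions are axisymmetric.

\subsection*{The mean velocity and the initial datum}
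The core is centered at $(v_3,J)=u(t,s)$, where $u=(u_1,u_2)$ solves
\[
(\p_t+u_1\p_s)u=0 .
\]
Let $t_{n_0}=10J_{n_0,0}$. We start with $u(t,s_{n_0})=(1,t-t_{n_0})$, smoothly truncated where $|t|$ exceeds a small constant. We call the characteristic lines of $u$ \emph{labels}, and we put
\[
w=(v_3,J)-u,\qquad \mu=u_2/u_1 .
\]
The stages are grouped in blocks of a fixed length $B$. At the start of each block, $u$ will be corrected by $O(\nu)$. For a large integer $m$, and for small $t$, we will maintain on stage $n$
\begin{equation}\label{U}
|\p_tu-(0,1)|\le\tfrac1{10},\qquad|\p_t^ju|\le\nu^{1-j}\quad(2\le j<m),\qquad|\p_t^mu|\lesssim\nu^{1-m}.
\end{equation}
Let $s(t)$ be the label $\mu=0$, and let $n(t)$ be the stage which contains $s(t)$, or $n_0$ initially. Parameters without an index refer to $n=n(t)$. We write
\[
[f]=\sum_{j\le m}\nu^j|\p_t^jf| .
\]

Let $f_n$ be the orbit of Proposition \ref{cycle} with $f_{n_0}=f_*$ and $\vartheta_n=\tau_{n+1}/\tau_n$. By truncation and mollification in $(\zeta,p)$, and truncation in $w$, choose $0\le\tilde f\in C_c^\infty$ as follows. It is supported in $0\le\zeta\le1$, $|p|\le2R_0$, $|w|\le M$. Its $w$-derivatives are bounded in $Y$ uniformly in $n_0$. Outside a set of $(\zeta,p)$ of area $O(1/M)$, it is within $M^{-1}\la V\ra^{-10}$ of $f_*(w,\varpi)$.

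Let $F_0$ be the datum whose free flow has the trace
\begin{equation}\label{data}
\chi(t)\,\tau^{-1}\nu^{-3}\tilde f(\zeta,w/\nu,p)\qquad\text{on }s=s_{n_0}.
\end{equation}
Here $\chi$ is smooth, equals one for $|\mu|\le J_{n_0,0}$, and vanishes for $|\mu|\ge(1+2\eta)J_{n_0,0}$. The support of $F_0$ lies within $O(J_{n_0,0})$ of the plane $s=s_{n_0}$, which is much less than the length of a leg. So $0\le F_0\in C_c^\infty(\Omega\times\R^3)$.

\subsection*{Five populations}
On each leg take smooth cutoffs $\chi_1$ and $\chi_2$ which equal one on
\[
\{|\zeta|+|p|\le P,\ |w|\le\Lambda^{1.1}\nu\}\quad\text{and}\quad\{|\zeta|+|p|\le\Lambda^{0.85},\ |w|\le\Lambda^2\nu\}
\]
respectively, and vanish outside the doubles of these sets. With $\mathcal T=\p_t+v\cdot\nabla_x+\rho_F$, we split $F=\Fc+\Fr+\Fe+\Fs+\Fh$.
\begin{itemize}
\item The \emph{core} $\Fc=\sum_i\Fc_i$ starts from $F_0$. The part $\Fc_i$ travels along leg $i$ and solves
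\[
\mathcal T\Fc_i=\chi_2Q^+(\Fc_i,\Fc_i)+2\chi_1Q^+(\Fc_i,F-\Fc).
\]
At the end of a step with threshold $J_+$ we multiply it by a smooth cutoff. The cutoff is one if $|\mu|\le(1+\eta)J_+$ and $|w|\le\Lambda^2\nu$. It is zero if $|\mu|\ge(1+2\eta)J_+$ or $|w|\ge2\Lambda^2\nu$.
\item A core particle which hits a ramp passes to $\Fr$. One which hits a rounded edge passes to $\Fe$. Afterwards $\mathcal T\Fr=\mathcal T\Fe=0$.
\item The \emph{shell} $\Fs$ is produced at the mirrors: $\mathcal T\Fs=2\sum_iQ^+(\Fc_i,\Fc_{i+1})$.
\item The \emph{halo} $\Fh$ receives all remaining gain terms, and what the cutoffs remove at the ends of steps.
\end{itemize}
Given $F$, monotone iteration defines these nonnegative functions, and their sum is $F$. They are $C^m$ in time by the proof of Lemma \ref{local}. We write $\Fr_j,\Fe_j,\Fs_j$ for the parts created in stage $j$.

Put $y=|(\zeta,p)|$. For an absolute constant $C_0$, Section 6 will show that
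\begin{equation}\label{C}
[\Fc_i]\le\frac{M^{C_0}}{\tau\nu^3}\,\tilde\omega,\qquad
\tilde\omega:=\frac{\omega_0(w/\nu,y)}{\la y\ra}\lesssim\la w/\nu\ra^{-33/16}\la y\ra^{-35/16}.
\end{equation}

\subsection*{The weight for the halo}
Let $n(s)$ be the stage of the position $s$, with $n(s)=n_0$ upstream and $n(s)=\infty$ for $s\ge0$. Put $l=\min(n(t),n(s))$. Define $W$ and $\Wf$ by \eqref{W}, with $(w,v_r)$ in the role of $(w,p)$, $d=|(w,v_r)|$, and
\[
K=K_l+u_2^2|s_{n(t)}|,\qquad\e=\nu_l+K^2 .
\]
Then $L\lesssim n$. We use this definition for $\mathrm{dist}(x,\mathcal C)\le c_0+3t$, with $c_0$ small, and put $W=\Wf=\la v\ra^{-6}$ elsewhere. Here we use the version of $u$ from the preceding block, which changes the weights only by a bounded factor.

Let $\mathcal A=W/\Wf\ge1$. Along every trajectory, for $t'\ge t$,
\begin{equation}\label{mono}
W(t')\gtrsim W(t),\qquad\Wf(t')\gtrsim\Wf(t),\qquad\mathcal A(t')\gtrsim\mathcal A(t).
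\end{equation}
This is clear if $d(t)\gtrsim1$, or if the particle starts outside the above region. Otherwise it moves forward and stays in the region. All wall slopes ahead of it are $O(K)$. So $v_r$ remains $O(|v_r|+K+|w|^2)$, and reflections change $v_3$ by $O(\e+d^2)$ in total. The quantity $J$ is conserved, $\dot u=(v_3-u_1)\p_su=O(|w|)$, and the later corrections of $u$ add up to $O(\e)$. Thus $w(t')-w(t)=o(|w|)+O(\e+d^2)$. These bounds give \eqref{mono}.

\begin{proposition}\label{outside}
Assume \eqref{U} and \eqref{C} up to some time. Then, up to that time, $[\Fh]\le N^{-1/2}W/\tau$ and $\rho_F\le\Lambda^3/\tau$. Moreover, along every core trajectory and over one stage,
\begin{equation}\label{forcing}
\int[\rho_F-\rho_{\Fc_i}]\,dt\lesssim N^{-1/3},\qquad
\int\frac{\tau\nu^3}{\tilde\omega}\,[\chi_1Q^+(\Fc_i,F-\Fc)]\,dt\lesssim\Lambda^{-0.1}.
\end{equation}
The last bound is proportional to the constant in \eqref{C} along the trajectory.
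\end{proposition}

\begin{proof}
Call $\Fr_j$ and $\Fe_j$ \emph{recent} if $n-j\le n^{0.41}$, and $\Fs_j$ recent if $n-j\le n^{0.26}$. Once a part is no longer recent we count it with the halo. For recent $j$ the parameters $M,N,H,\Lambda$ are comparable to those of stage $n$, and $\nu_j/\nu$ and $\tau_j/\tau$ are at most $\Theta^{o(1)}$. Call a particle \emph{slow} if $d\le\Theta^{10}\nu$. The core and the recent parts have $d\le\Theta\nu$, and they lie in the region
\[
\Sigma=\{|s-s(t)|^2\le\Theta\nu/\tau,\ |r-1|\le\Theta\nu\tau\}.
\]

We argue by continuity. Assume that $[\Fh]\le N^{-1/2}W/\tau$. Assume also that, in each stage, $\int[\rho_F]\,dt\le M^{C_0+1}$ over the slow part of every trajectory. We improve both bounds. Since $\p_t$ commutes with the billiard flow and $\rho_F\ge0$, Duhamel's formula gives
\begin{equation}\label{Duh}
[f]\lesssim\Big(1+\int[\rho_F]\,dt\Big)^m\Big([\text{inflow}]+\int[\mathcal Tf]\,dt\Big).
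\end{equation}
For the recent parts the first factor is at most $M^C$.

\emph{Step 1. Ramps and edges.} Both $\Fr_j$ and $\Fe_j$ are supported in $|v_r|\lesssim K_j$, $|w|\lesssim\Lambda^2\nu_j$. By \eqref{C} and \eqref{Duh},
\begin{equation}\label{crude}
[\Fr_j]+[\Fe_j]\lesssim\frac{M^C}{\tau_j\nu_j(\nu_j+|w|)^2}.
\end{equation}
The rays of $\Fr_j$ which reach a given point at a given time have values of $\beta$ within $\nu^{1/3}$ of each other. So Lemma \ref{ramp} applies to the supremum over $w$. It gives $[\Fr_j]\le\alpha(t,x,v_r)(\nu_j+|w|)^{-2}$, where $\|\alpha\|_1\lesssim M^C/\tau$ and, along any slow trajectory,
\begin{equation}\label{R}
\int\|\alpha\|_1\,dt\lesssim\frac{M^C}{N\Lambda H}.
\end{equation}

For given $|v|$ and $J$, the rays of $\Fe_j$ have area at most $\lambda^{1/2}$, since they hit arcs of length $\lambda$. Along a slow trajectory, apply Lemma \ref{cross} with $\iota=\lambda^{1/6}$. By convexity of $r$ we have $V_0\le\Theta^C$. The relevant values of $(|v|,J)$ lie within $C\Theta^{10}\nu$ of those of the trajectory. Integrating over them gives
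\begin{equation}\label{E}
\int\rho_{[\Fe_j]}\,dt\lesssim\lambda^{1/10}.
\end{equation}

\emph{Step 2. Shells.} At a mirror, the heights $\zeta_{\rm in}$ and $\zeta_{\rm out}$ relative to the two legs satisfy $|\zeta_{\rm in}|+|\zeta_{\rm out}|\ge2\Lambda|s-s_*|/\ell$. So, by \eqref{C}, the two streams overlap effectively over a length $\ell/\Lambda$.

First consider collisions in which a parent has $|w|\ge\Lambda^{0.9}\nu$. Apply Lemma \ref{gain}(ii) with
\[
\|\alpha\|_1\lesssim M^C\Lambda^{-0.9/16}\la\zeta_{\rm in}\ra^{-19/16}/\tau,\qquad S\lesssim M^C\Lambda H\la\zeta_{\rm out}\ra^{-2}/\tau,
\]
or with the legs exchanged. After summing over the mirrors, these collisions contribute at most $\Lambda^{-0.05}\Wf/\tau$. We count this with the halo.

In the other collisions the parents differ in velocity by about $2\Lambda\nu$. Put the parent farther from $v$ in the first slot of \eqref{Car}. The source is then at most $M^C\tau^{-2}\nu^{-3}\Lambda^{-2}(\la\zeta_{\rm in}\ra\la\zeta_{\rm out}\ra)^{-19/16}$. It is supported within $O(\Lambda^{0.9}\nu)$ of a sphere of radius about $\Lambda\nu$, which is symmetric about the mirror.

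Fix $(t,x)$ and a direction. The backward path does not depend on the speed. Where it crosses the overlap region, its slope relative to the mirror is constant up to sign and up to $O(\Lambda^{0.92})$. As the speed varies by $O(K_j)$, the center $u$ at the time of emission varies by $O(K_j|s_j|)\ll\nu_j$. Hence each mirror contributes only speeds in a set of length $O(\Lambda^{0.96}\nu_j)$, the chord of a spherical shell. Therefore
\begin{equation}\label{Sh}
[\Fs_j]\lesssim\frac{H^C}{\tau_jK_j^3}\,\mathbf 1_{E(t,x)},\qquad E(t,x)\subset\{d\lesssim K_j\},\qquad|E(t,x)|\lesssim\Lambda^{-0.03}K_j^3 .
\end{equation}

The bounds \eqref{R}, \eqref{E}, \eqref{Sh} and Lemma \ref{gain}(iii) give $\int[\rho_F-\rho_{\Fc}]\,dt\lesssim N^{-1/3}$ along slow trajectories. Together with \eqref{C}, this improves the assumption on $\int[\rho_F]\,dt$. Along a core trajectory the opposite stream at the mirrors contributes at most $\Lambda^{-0.05}$. This proves the first bound in \eqref{forcing}. The pointwise bound $[\rho_F]\le\Lambda^3/\tau$ follows from \eqref{crude} and \eqref{Sh}.

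\emph{Step 3. Sources of slow halo particles.} We integrate each source along a trajectory over one stage, and state the result in units of $\Wf/\tau$. The bounds include time derivatives, by the Leibniz rule.
\begin{itemize}
\item[(1)] \emph{Halo with halo.} Lemma \ref{gain}(iii) gives $n^C/N$.
\item[(2)] \emph{Edge with anything.} Every population is at most $\Lambda^2W/\tau$. Lemma \ref{gain}(v), H\"older's inequality and \eqref{E} give $\Theta^C\lambda^{1/15}$.
\item[(3)] \emph{Ramp with core, ramp, halo or shell.} Use Lemma \ref{gain}(ii) with $a=\nu_j$ and $K'\approx K_j$. For the first three partners, $S+K'\|\gamma\|_1/a\lesssim M^C\Lambda H/\tau$. From stage $j+2$ on, $\Fr_j$ is at height $\gtrsim K_j\tau_j/n$, while $\Fs_k$ stays below $CK_k|s_k|$. So $K_j\lesssim n^2K_k$ wherever both are present, and then $S+K'\|\gamma\|_\infty\lesssim H^C/\tau$. In all cases \eqref{R} gives $M^C/N$.
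\item[(4)] \emph{Shell with shell or halo.} The partner is at most $H^CW/\tau$. Lemma \ref{gain}(i), (iv) and \eqref{Sh} give $H^Ce^{Cn^{0.26}}\Lambda^{-0.01}$.
\item[(5)] \emph{Core with shell or halo.} By Lemma \ref{gain}(ii) the source is at most $H^C\la\zeta\ra^{-19/16}\Wf/\tau^2$, so its integral is at most $H^C$. The part where $|\zeta|+|p|\ge P$ gives only $H^C/P$. Indeed, a ray hits each of the $O(N^5)$ straight pieces of the wall at most once, $\pm\zeta$ is convex between reflections, and the curved pieces have total length at most $\Lambda^{-0.04}\tau$. On the rest of $\{\chi_1\ne1\}$ we have $|w|\ge\Lambda^{1.1}\nu$ and $|v_r|\lesssim K_n$, so $\mathcal A\gtrsim\Lambda^{0.09}$.
\item[(6)] \emph{Core with core, where $\chi_2\ne1$.} By Lemma \ref{omega} the source is at most $M^C\tau^{-2}\nu^{-3}\la w/\nu,y\ra^{-13/4}$. Here $\la w/\nu,y\ra\gtrsim\Lambda^{0.85}$, so the result is $\Lambda^{-0.05}$.
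\item[(7)] \emph{Cutoffs at the ends of steps.} The part with $|w|\ge\Lambda^2\nu$ gives $M^C\Lambda^{1/2}$, and there $\mathcal A\gtrsim\Lambda^{0.99}$. The part with $|\mu|\ge(1+\eta)J_+$ is negligible by \eqref{kill} below, whose proof uses only \eqref{C} and \eqref{forcing}.
\item[(8)] \emph{Parts which cease to be recent.} A ramp or edge part gives $\Lambda^3\tau/\tau_j\le\Lambda^3e^{-cn^{0.31}}$. A shell gives $H^C\tau/\tau_j\le H^Ce^{-cn^{0.16}}$.
\end{itemize}
Thus every contribution to the halo is at most $N^{-3/4}\mathcal A^{2/3}$.

Items (2), (3) and (5) also bound the part sent to the core by $H^C$. On the support of $\chi_1$ we have $\nu^3\Wf\lesssim\Lambda^{-1}\la w/\nu\ra^{-2}\lesssim P^C\Lambda^{-0.175}\tilde\omega$. This proves the second bound in \eqref{forcing}. Each of these three estimates is linear in the core.

\emph{Step 4. Fast halo particles.} Let $d\ge\Theta^{10}\nu$. Besides (1), the only sources come from collisions of the halo with the core or with recent parts. They vanish outside $\Sigma$, and Lemma \ref{gain}(i) bounds them by $\Lambda^3\Wf/\tau^2$. Outside $\Sigma$ we also have $[\rho_F]\lesssim1/\tau$.

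We claim that a fast particle spends a time $O(\tau/\Theta)$ in $\Sigma$ with $\mathcal A\le\Theta$. On $\Sigma$ we have $K\le\Theta^2\nu$. So $\mathcal A\le\Theta$ implies $|v_r|\gtrsim d/\Theta$ or $d\gtrsim1/\Theta$. In the first case, convexity of $r$ bounds the time by $C\Theta^2\nu\tau/d$. If only the second case holds, then $|v_3-u_1|\gtrsim d$ or $|v_\theta|\gtrsim d$. The particle then leaves $\Sigma$ within a time $\nu^{1/3}/d$, axially or by the centrifugal force. Finally, a particle enters the neighborhood of $\mathcal C$ only $O(1+|v|\tau)$ times per stage. This proves the claim.

So in each stage, either these sources and densities contribute $O(\Lambda^3/\Theta)$, or they contribute $O(\Lambda^3)$ and $\mathcal A\gtrsim\Theta$ from then on.

\emph{Step 5. Conclusion.} Sum over all stages up to $n$, using \eqref{mono}. With $\mathcal A$ and $\Wf$ evaluated at the endpoint of the trajectory, $\int[\rho_F]\,dt\lesssim M^C\mathcal A^{1/(3m)}$. The total source is $\lesssim n^CN^{-3/4}\mathcal A^{2/3}\Wf/\tau$. By \eqref{Duh}, $[\Fh]\lesssim M^CN^{-3/4}W/\tau$. This improves the assumption on the halo.
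\end{proof}

\section{Estimate for the core}

Fix a label. Put $\hat t=s/\tau$ and $f=\tau\nu^3u_1^2\Fc$. From now on $w$ denotes the normalized variable $((v_3,J)-u)/(\nu u_1)$, and $V=(w,\varpi)$. Derivatives $\p_t$ are taken at fixed $(x,v)$ with the normalizing factor frozen. The weight in a trap is
\[
\omega=\omega_0(w,\varpi)/\la\varpi/M\ra .
\]
It is comparable to $\tilde\omega$ up to a fixed power of $M$.

The variables $(w,p)$ differ from exact orthonormal velocity coordinates by $O(\nu^{1/2})$. We evaluate $Q^+$ in the exact coordinates. The difference is harmless below, where it enters only through upper bounds, H\"older continuous functions and continuous kernels.

In one stage a core particle changes its label by a time $O(\tau\Lambda^2\nu)$. So by \eqref{C} and \eqref{forcing}, along a ray in a trap and at a fixed label,
\begin{equation}\label{core}
\frac{df}{d\hat t}=\chi_2Q^+(f,f)-\rho_ff+g,\qquad\int|g|\,d\hat t\lesssim N^{-1/4}\omega .
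\end{equation}
Call a label \emph{good} in a step if $|\mu|\le(1-\eta)J_-$, where $J_-$ is the threshold of the preceding step. Since $\Lambda^2\nu\ll J_-$, all earlier gates are fully open for good labels. Every label which carries core particles into a step was good in the preceding step.

\subsection*{Rough bounds}
Lemma \ref{omega} and \eqref{basic} give $Q^+(\omega,\omega)\lesssim\la\zeta\ra^{-2}\la V\ra^{-13/4}$. A ray with $\varpi\ge M$ oscillates with amplitude about $\varpi/M$. So over a duration $\hat t$ in a trap,
\begin{equation}\label{trap}
\int\big(Q^+(\omega,\omega)+\rho_\omega\omega\big)\,d\hat t\lesssim(\hat t+N^{-1})\,\omega .
\end{equation}
The compression and the filter have length $O(n\ell)$. The same computation bounds the corresponding integral over them by $M^CN^{-1}\omega$.

Let $C_*$ be a large constant which depends only on the cycle, and choose $t_1\ll1/C_*$. By \eqref{trap} and \eqref{forcing}, if $|f|\le C_*\omega$ at the entrance of a trap, then $|f|\le2C_*\omega$ throughout the trap. This holds for all labels, good or not.

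The equation for $\p_t^jf$ is linear in $\p_t^jf$, with coefficients involving only $f$. Its other terms contain lower derivatives or are $o(1)$. So Gronwall's inequality propagates bounds on all derivatives. On good labels, as long as $|f|\le C_*\omega$, the top derivative satisfies
\begin{equation}\label{top}
\sup\frac{\nu_{n+B}^m|\p_t^mf|}\omega\Big|_{s_{n+B}}\le q^{mB}C_1^B\Big(\sup\frac{\nu_n^m|\p_t^mf|}\omega\Big|_{s_n}+C_{\rm low}\Big).
\end{equation}
Here $C_1$ \emph{does not depend on $m$}. The constant $C_{\rm low}$ depends only on $m$, $B$ and the bounds for derivatives of order less than $m$ at $s_n$.

If $|\mu|\ge(1+\eta/2)J_+$, no ray passes both a knife and the following gate. Only particles born during that passage remain. By the bound for the filter and \eqref{forcing}, each of the $n$ repetitions multiplies $\sup[f]/\omega$ by at most $N^{-1/2}$. The drift of labels is negligible compared with $\eta J_+$. Hence at the end of the step,
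\begin{equation}\label{kill}
[f]\le\nu^{10}\omega\qquad\text{if }|\mu|\ge(1+\eta)J_+ .
\end{equation}

\subsection*{The reference state}
For a given value of $u$, define $\Phi[u]$ along the true rays. In the traps it solves
\[
\frac{d\Phi}{d\hat t}=G_n(\hat t,w,\varpi)-\rho_n(\hat t)\Phi ,
\]
where $G_n$ and $\rho_n$ are evaluated at the corresponding time of the cycle. Between traps it is constant in physical units. It starts from $\tilde f$ at $s_{n_0}$, or from zero if the backward ray leaves the beam. The same value of $u$ is used in all earlier stages. Since $\rho_n\ge1/2$, Proposition \ref{cycle} gives
\begin{equation}\label{Phi}
\nu^j|\p_u^j\Phi|\lesssim_j\la V\ra^{-10},\qquad
|\Phi-f_n(\hat t,w,\varpi)|\lesssim\la V\ra^{-5}\big(M^{-c}+\mathbf 1_E\big).
\end{equation}
Here $c>0$, and for each $|v|$ and $J$ the set $E$ of rays has area $O(M^{-c})$.

To see the second bound, follow a ray with $|V|\le M^{c'}$ backwards through $c'\log M$ stages, with $c'$ small. Earlier contributions are damped by a power of $M$. Put the ray in $E$ if, at the entrance of one of these traps, it is outside the box, within $1/M$ of its ends, or within $1/M$ of a cut in $p$. Put it in $E$ also if it meets the exceptional set of $\tilde f$. For the other rays, Duhamel's formula for $\Phi$ agrees with that of the cycle \eqref{S}, up to \eqref{energy} and Proposition \ref{cycle}(b). The same formula shows that $f_n(\hat t)$ is piecewise H\"older continuous in $p$.

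\begin{proposition}\label{block}
Fix $B$, and let $n_0$ be large. Suppose that \eqref{U} and \eqref{C} hold, and that $|f-\Phi[u]|\le\delta_n\omega$ at $s=s_n$ on a label which is good through stage $n+B-1$. Then $|f-\Phi[u]|\lesssim_B\delta_n\omega$ in the traps of these stages. At $s=s_{n+B}$, if the label is still good, there is $u'$ such that
\[
|u'-u|\lesssim\delta_n\nu_n,\qquad|f-\Phi[u']|\le C_2\theta^B\delta_n\omega .
\]
The constant $C_2$ depends only on the cycle.
\end{proposition}

\begin{proof}
\emph{Step 1. Consistency.} We claim that along every ray in a trap, for some $c>0$,
\begin{equation}\label{cons}
\int\Big(|Q^+(\Phi,\Phi)-G_n(\hat t,w,\varpi)|+|\rho_\Phi-\rho_n|\Phi\Big)\,d\hat t\lesssim M^{-c}\omega .
\end{equation}
By the decay in \eqref{Phi}, we may restrict the ray and its parents to $|V|\le M^{c'}$, with $c'$ as small as we like. Lemma \ref{cross}, with $V_0\lesssim M^{2c'}N$, shows that the density of $E$ has time average $O(M^{-c})$ along the ray. Its contribution to $Q^+$ is bounded by the power $2/3$ of that density, as in Lemma \ref{gain}(v). So we may replace $\Phi$ by $f_n(\hat t,w,\varpi)$ in $Q^+(\Phi,\Phi)$ and $\rho_\Phi$.

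The integrand then vanishes inside the box, up to the negligible mollification of $U_h$. If $\varpi\ge M^{-1/2}$, the ray spends a fraction $O(M^{c'-1})$ of the time outside the box. If $\varpi\le M^{-1/2}$, then $U_h\le1/M$ on the ray, so $f_n(\hat t,w,(p^2+2U_h)^{1/2})$ is within $M^{-c}$ of $f_n(\hat t)$ in $L^1$. This proves \eqref{cons}. The same argument gives $\int|\rho_\Phi-\rho_n|\,d\hat t=o(1)$ whenever $\varpi$ is bounded.

Let $z=(f-\Phi)/\delta_n$. Since $M^{-c}\ll\delta_n$, the bounds \eqref{core}, \eqref{trap}, \eqref{cons} and Gronwall's inequality give $|z|\lesssim_B\omega$. On rays with bounded $\varpi$,
\begin{equation}\label{lin}
\frac{dz}{d\hat t}=-\rho_nz+2Q^+(f_n(\hat t),z)-\rho_z\Phi+g',\qquad\int|g'|\,d\hat t=o(1)\,\omega_0 .
\end{equation}
This is uniform in $w$, because the gain terms are $O(\la V\ra^{-13/4})=o(\omega_0)$ as $|w|\to\infty$.

\emph{Step 2. The limit.} It suffices to prove the conclusion along a subsequence of an arbitrary sequence of such situations with $n_0\to\infty$. Then $f_n(\hat t)\to f_*(\hat t)$, the intermediate states of the fixed point.

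Let $\bar z$ be the average of $z$ over the box and over the sign of $p$. Along a subsequence it converges weakly-$*$ to a function $h(\hat t,w,p)$ with $|h|\lesssim_B\omega_0$. By \eqref{cont}, the kernel of $Q^+(f_*(\hat t),\cdot)$ can be approximated by continuous kernels with compact support. Also $z$ is Lipschitz in $\hat t$ along rays, up to $o(1)$. Apply Lemma \ref{mix} on short intervals and integrate over $|v|$ and $J$. It follows that, after integration along any ray and locally uniformly in $V$, the terms $Q^+(f_n,z)$ and $\rho_z$ in \eqref{lin} can be replaced by $Q^+(f_*,h)(w,\varpi)$ and $\rho_h$.

Write $z=z^0+z^1$, where $z^0$ is the initial error transported with damping. In the $j$-th stage of the block, its limit $h^0$ satisfies $|h^0|\lesssim e^{-Aj/4}\omega_0$. Outside the exceptional rays, $z^1$ converges to a function of $(w,\varpi)$ given by Duhamel's formula for the cycle. Hence $h^1=h-h^0$ solves the linearized cycle with zero datum and source $2Q^+(f_*,h^0)-\rho_{h^0}f_*$. Increase $\theta<1$ slightly. Then Proposition \ref{cycle}(c) gives, in the $j$-th stage,
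\[
h=q^{-j}c\cdot\nabla_wf_*(\hat t)+O(\theta^j\omega_0),\qquad|c|\lesssim1,
\]
with constants independent of $B$. Consequently, with $G_*=Q^+(f_*(\hat t),f_*(\hat t))$,
\[
2Q^+(f_*,h)=q^{-j}c\cdot\nabla_wG_*+O(\theta^j\la V\ra^{-13/4}),\qquad\rho_h=O(\theta^j).
\]

\emph{Step 3. Return to the rays.} Insert these expressions in \eqref{lin} on every ray which passes the last knife, including the exceptional ones. On such rays $\varpi$ is bounded. Let $u'=u-\delta_n\nu_nu_1c$. By \eqref{Phi}, the function $(\Phi[u']-\Phi[u])/\delta_n$ solves the damped equation with source $q^{-j}c\cdot\nabla_wG_*+o(1)$. Where a backward ray leaves the beam, this function vanishes and $z$ is $o(\omega)$. Their difference at $s_{n+B}$ is therefore $O(\theta^B\omega)+o(\omega)$. On the rays which do not pass the last knife, $\Phi=0$ and $f=O(N^{-1/4}\omega)$. This completes the proof.
\end{proof}

\section{Finite time blow-up}

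\begin{proof}[Proof of Theorem \ref{main}]
We choose the constants in this order: the cycle, $C_*$, $t_1$, $B$, $m$, a constant $D$, and finally $n_0$. We prove by induction over blocks that \eqref{U} holds and that, at the start $s_n$ of each block, on good labels,
\begin{equation}\label{ind}
|f-\Phi[u]|\le\delta_n\omega,\qquad\nu_n^m|\p_t^mf|\le D\omega .
\end{equation}
At $n=n_0$ this follows from \eqref{data}, because collisions during the initial time $O(J_{n_0,0})$ are negligible.

\emph{Step 1. Bounds through a block.} By \eqref{U} and \eqref{Phi}, we have $\nu^m|\p_t^m(f-\Phi)|\le C_D\omega$. Apply the Landau--Kolmogorov interpolation inequality on time intervals of length $\nu$. It gives $\nu^j|\p_t^j(f-\Phi)|\le C_D\delta_n^{1/m}\omega$ for $j<m$. So at $s_n$, the derivatives of $f$ of order less than $m$ are bounded independently of $D$.

As long as \eqref{C} holds, Propositions \ref{outside} and \ref{block} give $|f|\le C_*\omega$ on good labels. The rough bounds then give $[f]\le C_D\omega$ in all traps of the block and in the next one. This includes the labels which are not good, since they were good one step earlier and are removed by \eqref{kill}. Passing from $\omega$ to $\tilde\omega$, and through a filter, costs a fixed power of $M$. Taking $C_0$ larger than this power improves \eqref{C}.

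Each of these estimates uses only earlier times. So by continuity and Lemma \ref{local}, the solution exists and satisfies \eqref{C} until the core has crossed the block.

Choose $m$ with $q^mC_1\le1/4$, and then $D\ge C_{\rm low}$. By \eqref{top}, the second bound in \eqref{ind} holds at $s_{n+B}$ with $D/2$ in place of $D$.

\emph{Step 2. The new mean velocity.} Fix an odd $\phi\in C_c^\infty(\R^2;\R^2)$ with $\phi(w)=w$ on a large ball. Then $\int\nabla\phi\,f_*\,dV$ is invertible. On good labels at $s=s_{n+B}$, define $\tilde u(t)$ near $u$ by
\[
\iint\phi\Big(\frac{(v_3,J)-\tilde u}{\nu_{n+B}}\Big)\Fc\,d\zeta\,dv=0 .
\]
Since $f_{n+B}$ is even in $w$, Proposition \ref{block} and \eqref{Phi} give $|\tilde u-u'|\lesssim\theta^B\delta_n\nu_{n+B}$. Hence $|f-\Phi[\tilde u]|\le C\theta^B\delta_n\omega$, with $C$ depending only on the cycle. We fix $B$ with $C\theta^B\le1/2$. Since $\delta_{n+B}/\delta_n\to1$, this proves \eqref{ind} at $s_{n+B}$.

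The implicit function theorem gives $|\p_t^m\tilde u|\le C_D\nu^{1-m}$. Also $|\tilde u-u|\lesssim\delta_n\nu$. Interpolating again,
\[
\nu^{j-1}|\p_t^j(\tilde u-u)|\le C_D\delta_n^{1/m},\qquad1\le j<m .
\]
Extend $\tilde u-u$ beyond the interval of good labels with the same bounds, and use the result as the new $u$. Since $\sum_n\delta_n^{1/m}<\infty$, the bounds \eqref{U} persist when $n_0$ is large. In particular $\mu$ remains increasing in $t$. The correction moves its zero by $O(\nu)$, which is much less than the width of the good interval. So good labels exist at every stage, and the induction is complete.

\emph{Step 3. The singularity.} Let $t_n$ be the time at which the label $\mu=0$ reaches $s_n$. Then $t_{n+1}-t_n\approx\tau_n$. So $t_n\uparrow T<\infty$, and
\[
\tau_n\lesssim T-t_n\lesssim n\tau_n .
\]
By Proposition \ref{outside} and Lemma \ref{local}, the solution exists on $[0,T)$ with the stated regularity. By \eqref{Phi} and Proposition \ref{block}, the core has normalized mass bounded below in a bounded set of $(\zeta,w,p)$. Since $F\ge\Fc$,
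\[
\|\rho_F(t_n)\|_\infty\gtrsim\frac1{\tau_n},\qquad\|F(t_n)\|_\infty\gtrsim\frac1{\tau_nq^{3n}} .
\]
These are the asserted lower bounds, because $\tau_n=\exp(-n^{0.9})$.

Finally, as $n_0\to\infty$, the function $\psi$ tends to zero in $C^\infty$ and its support shrinks to a point. The time $T$ tends to zero. The datum $F_0$ is supported in $|v|\le2$ and has mass $O(\nu_{n_0})$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACI} H. Andr\'easson, S. Calogero, R. Illner, On blowup for gain-term-only classical and relativistic Boltzmann equations, arXiv:math-ph/0402024.
\bibitem{BCGJVY} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, J. Yang, Finite time singularities in the Landau equation with very hard potentials, arXiv:2602.05981.
\bibitem{Bob} A. V. Bobylev, The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules, Soviet Sci. Rev. Sect. C Math. Phys. Rev. 7 (1988).
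\bibitem{Cao} Y. Cao, Rarefied gas dynamics with external fields under specular reflection boundary condition, arXiv preprint, 2020.
\bibitem{CFS} I. P. Cornfeld, S. V. Fomin, Ya. G. Sinai, \emph{Ergodic Theory}, Springer, 1982.
\bibitem{DL} R. J. DiPerna, P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, Ann. of Math. 130 (1989).
\bibitem{GTW} E. Gabetta, G. Toscani, B. Wennberg, Metrics for probability distributions and the trend to equilibrium for solutions of the Boltzmann equation, J. Stat. Phys. 81 (1995).
\bibitem{GHS} W. Golding, C. Henderson, L. Silvestre, Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations, arXiv:2605.20426.
\bibitem{Guo} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, Arch. Ration. Mech. Anal. 197 (2010).
\bibitem{GKTT} Y. Guo, C. Kim, D. Tonon, A. Trescases, Regularity of the Boltzmann equation in convex domains, Invent. Math. 207 (2017).
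\bibitem{Hal} B. Halpern, Strange billiard tables, Trans. Amer. Math. Soc. 232 (1977).
\bibitem{Hayes} W. D. Hayes, On hypersonic similitude, Quart. Appl. Math. 5 (1947).
\bibitem{HJKLP} L. He, J.-C. Jiang, J.-I. Kim, D. Lee, S. Park, A kinetic concentration criterion for large-data Boltzmann dynamics, arXiv:2610.12093.
\bibitem{Hess} H. F. Hess, Evaporative cooling of magnetically trapped and compressed spin-polarized hydrogen, Phys. Rev. B 34 (1986).
\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang, K. Zhou, On blow-up for the cut-off Boltzmann equation with very hard potentials, arXiv:2611.02970.
\bibitem{KL} C. Kim, D. Lee, The Boltzmann equation with specular boundary condition in convex domains, Comm. Pure Appl. Math. 71 (2018).
\bibitem{LRW} O. J. Luiten, M. W. Reynolds, J. T. M. Walraven, Kinetic theory of the evaporative cooling of a trapped gas, Phys. Rev. A 53 (1996).
\bibitem{Zhu} Y. Zhu, Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one, arXiv:2612.02164.
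\bibitem{NC} Finite-time singularities in the non-cutoff Boltzmann equation with very hard potentials, arXiv:2612.22151.
\end{thebibliography}

\end{document}
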